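\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\bi}{\boldsymbol i}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title[Optimal bounds for inhomogeneous random tensors]
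{Optimal Injective Norm Bounds for Inhomogeneous Gaussian Tensors
and Extensions to Arbitrary Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound the expected injective norm of a Gaussian tensor with
independent entries in terms of its fibre variances and its largest
entries. The bound is optimal in these parameters up to an absolute
constant, uniformly in the order $d$. In particular, the best constant
in the theorem of Dai and Wang is of order $\sqrt{d\log d}$. The
resulting fibre comparison holds uniformly for all $\ell_p$ injective
norms with $1\le p\le2$. We then prove a two-sided Chevet-type formula
for arbitrary independent centred entries and arbitrary unconditional
norms. As an application, we prove the conjecture of Lata\l a and
\'Swi\k atkowski on the spectral norm of weighted Rademacher matrices.
\end{abstract}
\maketitle

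\section{Introduction and main results}

Let $d\ge2$ and $\cI=[n_1]\times\cdots\times[n_d]$. A real tensor
$U=(U_{\bi})_{\bi\in\cI}$ defines a multilinear form in
$x=(x^{(1)},\ldots,x^{(d)})$ and a Euclidean injective norm,
\[
 U(x)=\sum_{\bi\in\cI}U_{\bi}x_{\bi},\qquad
 x_{\bi}=\prod_{r=1}^dx^{(r)}_{i_r},\qquad
 \norm U_{\inj}=\sup_{\norm{x^{(r)}}_2\le1}|U(x)|.
\]
Our basic model is $U=(a_{\bi}g_{\bi})$, where $A=(a_{\bi})$ is
nonnegative and the $g_{\bi}$ are independent standard Gaussian
variables. Let $\cF_r$ be the set of lines in $\cI$ along which only
$i_r$ varies, called mode-$r$ fibres. Let $A_f$ be the restriction of
$A$ to a fibre $f$, and let $a_1^*\ge a_2^*\ge\cdots$ be the ordered
entries of $A$. Put
\[
 \sigma_r(A)=\max_{f\in\cF_r}\norm{A_f}_2,\qquad
 \sigma(A)=\max_r\sigma_r(A),\qquad
 \beta(A)=\max_la_l^*\sqrt{\log(l+1)}.
\]
It is classical that $\beta(A)$ is comparable to $\E\max_{\bi}|U_{\bi}|$;
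see \cite[Lemma~2.1]{DW26}.

For matrices, Lata\l a, van Handel and Youssef~\cite{LVHY18} showed
that the expected norm has order $\sigma(A)+\beta(A)$. For tensors on
$[n]^d$, Boedihardjo~\cite{Boed} proved
\begin{equation}\label{eq:boed}
 \E\norm U_{\inj}\le\sqrt{2d}\sum_{r=1}^d\sigma_r(A)
 +Cd^3(\log n)^2a_1^*.
\end{equation}
Dai and Wang~\cite{DW26} recently obtained the dimension-free estimate
\begin{equation}\label{eq:DW}
 c\,[\sigma(A)+\beta(A)]\le\E\norm U_{\inj}\le C_d\,[\sigma(A)+\beta(A)].
\end{equation}
They do not optimize $C_d$, and their proof contains a factor $2^d$.
For identically distributed entries, Lin and Lu~\cite{LL26} compared
the expected norm with the expected largest fibre norm, with the
optimal constant $C\sqrt{d\log d}$.

Other norms and other distributions have been studied mainly for
matrices. Lata\l a and Strzelecka~\cite{LS} treated Gaussian
$\ell_p\to\ell_q$ norms for $p\le2\le q$. Bednorz, Martynek and
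Meller~\cite{BMM26} gave a candidate proof of the sharp dependence on
the exponents. Pellegrino and Teixeira~\cite{PT26} covered the
remaining $p,q$, with constants depending on them. For Rademacher
entries, Lata\l a and \'Swi\k atkowski~\cite{LSw22} proved a lower bound
for the spectral norm and conjectured that it is sharp.
Lata\l a~\cite{Lat24} confirmed this for $\{0,1\}$ coefficients, and
in general up to a factor $\log\log\log n$.

These results leave open the true dependence on $d$ in \eqref{eq:DW},
and the form that the estimate should take for other norms and other
entries. We address both questions.

\subsection{Main results}
Throughout, $\lesssim$, $\gtrsim$ and $\asymp$ involve only absolute
constants. In particular, they never hide a dependence on $d$. Let
$\sigma_1^*\ge\cdots\ge\sigma_d^*$ be the ordered values of the
$\sigma_r(A)$, and set
\[
 \Sigma(A)=\Big(\sum_{r=1}^d(\sigma_r^*)^2\log(r+1)\Big)^{1/2}.
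\]

\begin{theorem}[Optimal Euclidean bound]\label{thm:euclid}
For every order, all dimensions and every $A$,
\begin{equation}\label{eq:main}
 \E\norm{(a_{\bi}g_{\bi})}_{\inj}\lesssim\Sigma(A)+\beta(A).
\end{equation}
Moreover, for all $s_1\ge\cdots\ge s_d>0$ and $\beta_0>0$,
\begin{equation}\label{eq:extremal}
 \sup\E\norm{(a_{\bi}g_{\bi})}_{\inj}
 \asymp\Big(\sum_{r=1}^ds_r^2\log(r+1)\Big)^{1/2}+\beta_0,
\end{equation}
where the supremum runs over all order-$d$ tensors $A$ with
$\beta(A)\le\beta_0$ and $\sigma_r(A)\le s_r$ for every $r$.
\end{theorem}

\begin{remark}[Comparison with earlier bounds]
We have $\Sigma(A)\le\sqrt{d\log(d+1)}\,\sigma(A)$. So \eqref{eq:DW} holds
with $C_d\lesssim\sqrt{d\log d}$, which is optimal by
\eqref{eq:extremal}, and the term $\beta(A)$ needs no factor depending
on $d$. Since $r\sigma_r^*\le\sum_s\sigma_s(A)$, we also have
$\Sigma(A)\le\sum_r\sigma_r(A)$. Up to absolute constants, this removes
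the factor $\sqrt{2d}$ from \eqref{eq:boed} and replaces
$d^3(\log n)^2$ by $\sqrt{d\log n}$.
\end{remark}

Next let $\bp\in[1,2]^d$, with conjugate exponents $q_r\in[2,\infty]$.
Let $\norm U_{\bp}$ be the supremum of $|U(x)|$ subject to
$\norm{x^{(r)}}_{p_r}\le1$ for all $r$. Define $\Sigma_{\bp}(A)$ as
above, using $\sigma_r=\max_{f\in\cF_r}\norm{A_f}_{q_r}$, and put
$\mu_r=\max_{f\in\cF_r}\E\norm{U_f}_{q_r}$.

\begin{theorem}[$\ell_p$ injective norms]\label{thm:lp}
For $U=(a_{\bi}g_{\bi})$ and every $\bp\in[1,2]^d$,
\[
 \E\norm U_{\bp}\lesssim
 \Sigma_{\bp}(A)+\Big(\sum_{r=1}^d\mu_r^2\Big)^{1/2}+\beta(A).
\]
\end{theorem}

Since $\mu_r\lesssim\min\{q_r,\log(n_r+1)\}^{1/2}\sigma_r$, the case $d=2$
contains the bound that is the subject of \cite{BMM26}. The next
corollary allows random amplitudes, so it applies to the sparse
Gaussian tensors of \cite{DW26}.

\begin{corollary}[Fibre comparison]\label{cor:fibre}
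Let $U=(a_{\bi}g_{\bi})$, where $A$ is integrable and independent of
$(g_{\bi})$. Put $F(U)=\max_r\max_{f\in\cF_r}\norm{U_f}_{q_r}$. For
every $\bp\in[1,2]^d$,
\[
 \E F(U)\le\E\norm U_{\bp}\lesssim\sqrt{d\log d}\;\E F(U).
\]
The factor $\sqrt{d\log d}$ is optimal for $\bp=(2,\ldots,2)$.
\end{corollary}

For general entries and norms, we use slices in place of fibres. Let
$\cV=\{(r,i):r\in[d],\,i\in[n_r]\}$ be the set of coordinates, so that
$x\in\R^{\cV}$. Write $v\in\bi$ if $v=(r,i_r)$ for some $r$. For a
bounded nonempty $T\subset\R^{\cV}$, put $\norm X_T=\sup_{x\in T}|X(x)|$.

We treat two models $X=(a_{\bi}\xi_{\bi})$ together. The $\xi_{\bi}$ are
independent. Either they are all standard Gaussian and we set
$b=\infty$, or they are all Rademacher and we set $b=1$. For a vector
$c$ and $s\ge0$, define
\[
 \norm c_{(s)}=\sup\{\langle c,z\rangle:\norm z_2^2\le s,\ \norm z_\infty\le b\}.
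\]
This equals $\sqrt s\norm c_2$ in the Gaussian model. In both models,
\begin{equation}\label{eq:scaling}
 \norm c_{(s)}\le\norm c_{(us)}\le\sqrt u\,\norm c_{(s)},\qquad u\ge1.
\end{equation}
Throughout, $(\zeta_v)_{v\in\cV}$ are independent exponential variables
of mean one. Set
\[
 c_v(x)=(a_{\bi}x_{\bi})_{\bi\ni v},\qquad
 w_r=\E\sup_{x\in T}\sum_{i\in[n_r]}\norm{c_{(r,i)}(x)}_{(\zeta_{r,i})}.
\]

\begin{theorem}[Arbitrary entries and unconditional norms]\label{thm:slice}
Suppose that $T$ is invariant under changes of signs of the
coordinates. In both models,
\begin{equation}\label{eq:slice}
 \max_{r}w_r\lesssim\E\norm X_T\lesssim\sum_{r=1}^dw_r.
\end{equation}
If $X$ has arbitrary independent centred integrable entries, then
\eqref{eq:slice} holds with $b=1$, $a_{\bi}=|X_{\bi}|$, and each $w_r$
averaged also over $X$.
\end{theorem}

For $d=2$, Gaussian entries and constant $A$, this is Chevet's
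inequality~\cite{Chevet} for unconditional norms, up to constants.
Theorem~\ref{thm:slice} also gives matching bounds, for fixed $d$, for
centred Bernoulli tensors. For these the estimate of \cite{DW26} can
lose a factor $\sqrt{\log n}$.

For Rademacher matrices we can evaluate \eqref{eq:slice}. Write $\odot$
for the entrywise product and $\norm\cdot$ for the spectral norm. For an
$n\times n$ matrix $A$, put
\[
 R_A(s)=\sup\Big\{\norm{A\odot Z}:|Z_{ij}|\le1,\ \sum_{i,j}Z_{ij}^2\le s\Big\}.
\]
For $s\ge1$, Hitczenko's estimate~\cite{Hit93} shows that $R_A(s)$ is
comparable to the supremum of
$\|\sum a_{ij}\varepsilon_{ij}x_iy_j\|_{L_s}$ over unit vectors $x,y$.
Let $A^I$ be $A$ with the rows and columns indexed by $I$ set to zero.

\begin{theorem}[The Lata\l a--\'Swi\k atkowski conjecture]\label{thm:rad}
For every $n\times n$ matrix $A$ and independent Rademacher variables
$\varepsilon_{ij}$,
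\begin{equation}\label{eq:rad}
 \E\norm{A\odot\varepsilon}\asymp
 \sigma(A)+\max_{1\le k\le n}\min_{|I|\le k}R_{A^I}(\log(k+1)).
\end{equation}
\end{theorem}

The lower bound in \eqref{eq:rad} is the theorem of \cite{LSw22}. We
prove the upper bound.

\begin{remark}[Scope]
We do not claim that the dependence on $d$ in Theorem~\ref{thm:lp} is
optimal for fixed exponents below $2$. The quantities $w_r$ are still
expected suprema, although of sums of nonnegative terms. We do not
evaluate them for Rademacher tensors with $d\ge3$.
\end{remark}

\subsection{Proof strategy}
All the upper bounds come from one chaining inequality,
Proposition~\ref{prop:chain}. We give each coordinate of a test vector a
weight, and we group the entries into levels according to these weights.
One level is controlled by counting monomials. This is the rank argument
of Lata\l a and Nayar~\cite{LN20}; a related moment method appears in
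\cite{DM26}. The choice of levels is controlled by its entropy at the
random maximizer, as in information-theoretic chaining~\cite{AAV18}. The
entropy estimate is a form of Talagrand's lower bound for exponential
processes~\cite{Tal94}, which is also used in \cite{BMM26}. We prove it
by a direct coupling.

It remains to choose the weights. For Theorems~\ref{thm:euclid}
and~\ref{thm:lp}, we delete the sparsest slice repeatedly. Reciprocal
weights and a different deletion procedure occur in \cite{LL26}. For
Theorem~\ref{thm:slice}, we minimize a convex functional and use the
log-concavity of the resulting conditional laws. The latter device is
borrowed from work on Talagrand's convexity problem~\cite{HST26}.
Theorem~\ref{thm:rad} then follows by clustering the rows whose
exponential variables are atypically large.

\section{A weighted chaining inequality}\label{sec:chain}

In this section $X=(a_{\bi}\xi_{\bi})$ is either of the two models. Put
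$\psi(u,h)=hu^2$ if $b=\infty$, and $\psi(u,h)=\min\{|u|,hu^2\}$ if
$b=1$. This function is nondecreasing and subadditive in $h$. For
$p\ge2$ and $h>0$,
\begin{equation}\label{eq:moment}
 \Big\|\sum_{\bi}c_{\bi}\xi_{\bi}\Big\|_{L_p}\le\frac ph+\sum_{\bi}\psi(c_{\bi},h).
\end{equation}
Indeed, bound the terms with $h|c_{\bi}|>b$ by their absolute values.
The vector $c'$ of the remaining coefficients contributes at most
$\sqrt p\norm{c'}_2\le p/h+h\norm{c'}_2^2$.

\begin{proposition}[Weighted chaining]\label{prop:chain}
Let $T\subset\R^{\cV}$ be finite, let $t:T\to(0,\infty)^{\cV}$, and let
$\omega\in(0,1]^{\cV}$. Define
\[
 h_{\bi}(x)=\max\Big\{\max_{v\in\bi}\frac1{t_v(x)},\
 \sum_{v\in\bi}\frac{\omega_v}{t_v(x)}\Big\}.
\]
Then
\begin{equation}\label{eq:chain}
 \E\norm X_T\lesssim
 \max_{x\in T}\sum_{\bi}\psi(a_{\bi}x_{\bi},h_{\bi}(x))
 +\E\max_{x\in T}\sum_vt_v(x)\Big(\zeta_v+\log\frac1{\omega_v}\Big).
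\end{equation}
\end{proposition}

\subsection{Moment and entropy estimates}
For $\cJ\subseteq\cI$, write $X_{\cJ}(x)=\sum_{\bi\in\cJ}X_{\bi}x_{\bi}$.
Let $D_k(\cJ)$ be the number of distinct monomials
$x_{\bi_1}\cdots x_{\bi_k}$ with $\bi_1,\ldots,\bi_k\in\cJ$. We use the
convention $0/0=0$.

\begin{lemma}[A single level]\label{lem:rank}
For every integer $k\ge1$,
\[
 \E\max_{x\in T}\frac{X_{\cJ}(x)^{2k}}{\E X_{\cJ}(x)^{2k}}\le D_k(\cJ).
\]
\end{lemma}
\begin{proof}
Expand $X_{\cJ}(x)^k$ as a polynomial in $x$. Its coefficients span a
subspace of $L_2$ of dimension at most $D_k(\cJ)$, and this subspace
contains every $X_{\cJ}(x)^k$. Let $(f_l)$ be an orthonormal basis of
it. By Cauchy--Schwarz, each $f$ in the subspace satisfies
$f^2\le(\E f^2)\sum_lf_l^2$ almost surely. Taking expectations of
$\sum_lf_l^2$ gives the claim.
\end{proof}

We write $H$ for Shannon entropy. For a vector $\tau$, let $\tau^{(j)}$
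be obtained by replacing the coordinates smaller than $2^{-j}$ by zero.

\begin{lemma}[Entropy of the levels]\label{lem:entropy}
If a random vector $\tau$ takes values in a finite set
$\mathcal T\subset\{1,\frac12,\frac14,\ldots\}^{\cV}$, then
\[
 \sum_{j\ge0}2^{-j}H(\tau^{(j)})\le6\,\E\max_{t\in\mathcal T}\sum_vt_v\zeta_v.
\]
\end{lemma}
\begin{proof}
Reveal the indicators $\chi_{j,v}=\one\{\tau_v=2^{-j}\}$ one at a time,
by increasing $j$ and in a fixed order of $v$ within each level. Let
$p_{j,v}$ be the conditional probability that $\chi_{j,v}=1$ given the
earlier indicators. Put $q_{j,v}=\sum_{l\le j}p_{l,v}$. For
$0<p\le q$ and $p\le1$, the binary entropy of $p$ is at most
$p\log(1/p)+p\le p\log(1/q)+q$. The chain rule therefore gives
\begin{equation}\label{eq:chainrule}
 \sum_j2^{-j}H(\tau^{(j)})
 \le2\sum_{j,v}2^{-j}\,\E\Big[\chi_{j,v}\log\frac1{q_{j,v}}\Big]
 +2\sum_{j,v}2^{-j}\,\E q_{j,v}.
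\end{equation}
The last sum equals $2\sum_v\E\tau_v$. By Jensen's inequality, this is at
most $2\,\E\max_t\sum_vt_v\zeta_v$.

To bound the first sum, we generate the indicators from the independent
uniform variables $V_v=\ee^{-\zeta_v}$. Starting with $\gamma_{-1,v}=0$,
define successively
\[
 \gamma_{j,v}=\gamma_{j-1,v}+(1-\gamma_{j-1,v})p_{j,v},\qquad
 \chi_{j,v}=\one\{\gamma_{j-1,v}<V_v\le\gamma_{j,v}\},
\]
where $p_{j,v}$ is evaluated at the indicators already generated. Given
those indicators, the $V_v$ remain independent. If $v$ has not been
selected before step $(j,v)$, then $V_v$ is uniform on
$(\gamma_{j-1,v},1)$. If it has been selected, then $p_{j,v}=0$. So the
generated indicators have the correct joint law.

When $\chi_{j,v}=1$, we have $V_v\le\gamma_{j,v}\le q_{j,v}$, that is,
$\log(1/q_{j,v})\le\zeta_v$. Hence the first sum on the right of
\eqref{eq:chainrule} is at most
$\E\sum_v\tau_v\zeta_v\le\E\max_t\sum_vt_v\zeta_v$.
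\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Both sides of \eqref{eq:chain} are homogeneous in $(A,t)$, so assume
$\max_{x,v}t_v(x)=1$. Rounding the weights up to powers of two does not
increase the first term and at most doubles the second. We may therefore
assume that all weights are powers of two.

Let $Y\in T$ maximize $|X(x)|$, and put $\tau=t(Y)$. The sets
\[
 \cJ_j=\{\bi:2^{j-1}<h_{\bi}(Y)\le2^j\},\qquad j\ge0,
\]
partition $\cI$. Every $\bi\in\cJ_j$ has all its coordinates in
$W_j=\{v:\tau_v\ge2^{-j}\}$, so $\cJ_j$ is determined by $\tau^{(j)}$.
A monomial $\prod_vx_v^{\alpha_v}$ counted by $D_k(\cJ_j)$ is supported
on $W_j$ and satisfies $\sum_v\alpha_v\omega_v/(2^j\tau_v)\le k$. Using
$(1-\ee^{-u})^{-1}\le1+1/u$, we obtain
\[
 D_k(\cJ_j)\le\ee^k\prod_{v\in W_j}\sum_{\alpha\ge0}
 \ee^{-\alpha\omega_v/(2^j\tau_v)}\le\ee^{k+N_j},\qquad
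 N_j=\sum_{v\in W_j}\log\Big(1+\frac{2^j\tau_v}{\omega_v}\Big).
\]

Let $P_j$ be the probability of the observed value of $\tau^{(j)}$, and set
\[
 k_j=\lceil N_j+\log(1/P_j)\rceil+j+1.
\]
This is a function of $\tau^{(j)}$. For each fixed value of $\tau^{(j)}$,
form the random variable
$\max_{x\in T}|X_{\cJ_j}(x)|/\|X_{\cJ_j}(x)\|_{L_{2k_j}}$, with $\cJ_j$
and $k_j$ held fixed. Let $Q_j$ be the one belonging to the observed
value. By Lemma~\ref{lem:rank} and Markov's inequality,
\[
 \Prob\{Q_j>u\mid\tau^{(j)}\}
 \le P_j^{-1}\ee^{k_j+N_j}u^{-2k_j}\le(\ee/u)^{2k_j}.
\]
Since $k_j\ge j+1$, integration gives $\E[Q_j\mid\tau^{(j)}]\le2\ee$, and a
union bound gives $\E\sup_jQ_j\lesssim1$.

Now \eqref{eq:moment} with $h=2^j$ yields
\[
 |X_{\cJ_j}(Y)|\le Q_j\Big(2^{1-j}k_j
 +2\sum_{\bi\in\cJ_j}\psi(a_{\bi}Y_{\bi},h_{\bi}(Y))\Big).
\]
Summing over $j$ and taking expectations, we find
\[
 \E\norm X_T\lesssim\max_{x\in T}\sum_{\bi}\psi(a_{\bi}x_{\bi},h_{\bi}(x))
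 +\sum_{j\ge0}2^{-j}\big(\E N_j+H(\tau^{(j)})+j+2\big).
\]
The entropies are bounded by Lemma~\ref{lem:entropy}. Next,
\[
 \sum_j2^{-j}N_j\le\sum_v\tau_v\sum_{l\ge0}2^{-l}\log\frac{2^{l+1}}{\omega_v}
 \lesssim\sum_v\tau_v\Big(1+\log\frac1{\omega_v}\Big).
\]
By Jensen's inequality, the last term of \eqref{eq:chain} dominates this
sum. It also dominates $\max_{x,v}t_v(x)=1$, which accounts for the
terms $j+2$.
\end{proof}

\section{Gaussian tensors}\label{sec:gauss}

We now prove Theorems~\ref{thm:euclid} and~\ref{thm:lp} and
Corollary~\ref{cor:fibre}. Assume $A\ne0$. For $\bk\in\cI$ and
$v=(r,i)$, let $\bk[v]$ be $\bk$ with its $r$th index replaced by $i$. For
$s\in[0,\infty)^{\cV}$, put
\[
 M(s)=\max_{\bk\in\cI}\sum_{r=1}^d
 \norm{\big(a_{\bk[r,i]}^2s_{r,i}\big)_{i\in[n_r]}}_{q_r/2}.
\]

\subsection{Choice of the weights}
\begin{lemma}[Deleting the sparsest slice]\label{lem:peel}
Suppose that $\norm{x^{(r)}}_{p_r}\le1$ for all $r$ and that no
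coordinate of $x$ vanishes. There is $t\in[0,\infty)^{\cV}$ such that,
for all $\epsilon>0$ and $s\in[0,\infty)^{\cV}$,
\[
 \sum_{\bi}a_{\bi}^2x_{\bi}^2\max_{v\in\bi}\frac1{t_v+\epsilon}\le2,
 \qquad\sum_vt_vs_v\le2M(s).
\]
\end{lemma}
\begin{proof}
For $v=(r,i)$, put $\pi_v=|x_v|^{p_r}$ and $y_v=|x_v|^{2-p_r}\le1$, so
that $x_v^2=\pi_vy_v$. The product measure
$\pi_{\bi}=\prod_{v\in\bi}\pi_v$ has mass at most one. For a measure $\nu$
on $\cI$, set
\[
 u_v(\nu)=y_v\sum_{\bk}\nu(\bk)a_{\bk[v]}^2.
\]

We construct product sets $\cI=B_0\supset B_1\supset\cdots$, ending with
the empty set. Given $B_l\ne\varnothing$, put $P_l=\pi(B_l)$ and
$\nu_l=P_l^{-1/2}\pi\one_{B_l}$. Among the coordinates used by $B_l$,
choose $v_l$ minimizing $u_v(\nu_l)$, and call the minimum $m_l$. Remove
the slice $S_l=\{\bi\in B_l:v_l\in\bi\}$ to obtain $B_{l+1}$.

Define $\nu=\sum_lP_l^{-1/2}\pi\one_{S_l}$ and $t_v=u_v(\nu)$. The $P_l$
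decrease, so $\nu\ge\nu_l$ for every $l$. With the last $P_{l+1}$ equal to
zero,
\[
 \nu(\cI)=\sum_l\frac{P_l-P_{l+1}}{\sqrt{P_l}}
 \le2\sum_l\big(\sqrt{P_l}-\sqrt{P_{l+1}}\big)\le2.
\]
The vector $(y_{r,i})_i$ lies in the unit ball of $\ell_{p_r/(2-p_r)}$,
the dual of $\ell_{q_r/2}$. H\"older's inequality thus proves the second
assertion.

For the first, note that $t_v\ge u_v(\nu_l)\ge m_l$ whenever
$v\in\bi\in S_l$. If $\bk$ has law $\pi(\cdot\mid B_l)$, then
$\bk[v_l]$ has law $\pi(\cdot\mid S_l)$. Consequently,
\[
 \sum_{\bi\in S_l}a_{\bi}^2x_{\bi}^2
 \le y_{v_l}\sum_{\bi\in S_l}a_{\bi}^2\pi_{\bi}
 =m_l\,\frac{\pi(S_l)}{\sqrt{P_l}}=m_l\,\nu(S_l).
\]
Divide by $m_l+\epsilon$ and sum over $l$.
\end{proof}

\subsection{The fibre maximum}
\begin{lemma}[Average of $M$]\label{lem:M}
We have $\E M(\zeta)\lesssim\sum_r\mu_r^2+\beta(A)^2$.
\end{lemma}
\begin{proof}
Write $\zeta_v=(g_v^2+g_v'^2)/2$ with independent standard Gaussian
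variables. Since $M$ is sublinear,
\[
 \E M(\zeta)\le\E\max_{\bk}\sum_rN_{\bk,r}^2,\qquad
 N_{\bk,r}=\norm{(a_{\bk[r,i]}g_{r,i})_i}_{q_r}.
\]
Number the entries of $A$ in decreasing order. Let $l_r(\bk)$ be the
smallest number occurring on the mode-$r$ fibre through $\bk$. Then
$N_{\bk,r}$ depends only on this fibre and is $a^*_{l_r(\bk)}$-Lipschitz
in $g$. Jensen's inequality gives $a_1^*\le\sigma_r\lesssim\mu_r$, so
$\E N_{\bk,r}^2\le\mu_r^2+(a_1^*)^2\lesssim\mu_r^2$.

We use the following observation. Suppose that each function $F_\alpha$
of $g$ is $a^*_{l(\alpha)}$-Lipschitz, and that for every $l$ at most
$dl^2$ indices have $l(\alpha)\le l$. Then
\begin{equation}\label{eq:union}
 \E\max_\alpha(F_\alpha-\E F_\alpha)_+^2\lesssim
 \Lambda^2,\qquad\Lambda^2=2\beta(A)^2+(a_1^*)^2\log d.
\end{equation}
Indeed, list the functions by increasing $l(\alpha)$. The $m$th has
Lipschitz constant at most $\Lambda/\sqrt{\log(m+1)}$. By Gaussian
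concentration, the largest deviation exceeds $u\Lambda$ with probability
at most $\sum_{m\ge1}(m+1)^{-u^2/2}$. Integrating over $u\ge2$ gives
\eqref{eq:union}.

Choose $r(\bk)$ minimizing $l_r(\bk)$, and put
\[
 F_{\bk}^2=\sum_{r\ne r(\bk)}N_{\bk,r}^2,\qquad
 l(\bk)=\min_{r\ne r(\bk)}l_r(\bk).
\]
Different modes use different Gaussian variables, so $F_{\bk}$ is
$a^*_{l(\bk)}$-Lipschitz. If $l(\bk)\le l$, then $\bk$ lies on a mode-$r$
fibre through one of the first $l$ entries, $\bi$, and on a fibre of
another mode through one of them, $\bi'$. Thus $\bk=\bi[r,i'_r]$, and there
are at most $dl^2$ such $\bk$. Also, at most $dl$ fibres contain one of
the first $l$ entries.

Hence \eqref{eq:union} applies both to the $F_{\bk}$ and to the family of
distinct functions $N_{\bk,r}$. The lemma follows from
$\sum_rN_{\bk,r}^2=N_{\bk,r(\bk)}^2+F_{\bk}^2$ and
$(a_1^*)^2\log d\lesssim\sum_r\mu_r^2$.
\end{proof}

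\subsection{Sharpness}
The packing argument below refines the one used for equal dimensions
in~\cite{LL26}.

\begin{lemma}[Constant profiles]\label{lem:lower}
If $n_1\ge\cdots\ge n_d\ge2$, then
$\E\norm{(g_{\bi})}_{\inj}\gtrsim(\sum_rn_r\log(r+1))^{1/2}$.
\end{lemma}
\begin{proof}
Put $\alpha_r=(n_r-1)/2$ and $\alpha=\sum_r\alpha_r$, so that
$\alpha\ge r\alpha_r$. For $x,y$ in the product of the unit spheres, let
$\theta_r=1-\langle x^{(r)},y^{(r)}\rangle^2$. Fix $x$ and let $y$ be
uniform. Then $\theta_r$ has the law
$\mathrm{Beta}(\alpha_r,\frac12)$, which stochastically dominates
$\mathrm{Beta}(\alpha_r,1)$. Hence
\[
 \E\ee^{-\lambda\theta_r}\le\Gamma(\alpha_r+1)\lambda^{-\alpha_r}
 \le(2\alpha_r/\lambda)^{\alpha_r}.
\]
Taking $\delta=1/(4\ee)$ and $\lambda=\alpha/\delta$ gives
\[
 \Prob\Big\{\sum_r\theta_r\le\delta\Big\}
 \le\ee^{\alpha}\prod_r(2\delta\alpha_r/\alpha)^{\alpha_r}
 \le\prod_r(2r)^{-\alpha_r}.
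\]
So a maximal set of points with pairwise $\sum_r\theta_r>\delta$ has at
least $\prod_r(2r)^{\alpha_r}$ elements. The corresponding unit product
tensors have inner products at most $\ee^{-\delta/2}$. Sudakov's
minoration gives the result.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Order the modes so that $\sigma_1\ge\cdots\ge\sigma_d$. Put
$\omega_{r,i}=1/(r(r+1))$ and
$K^2=\Sigma_{\bp}(A)^2+\sum_r\mu_r^2+\beta(A)^2$. Let $T$ be a finite set of
test vectors without zero coordinates. Apply Proposition~\ref{prop:chain}
with the weights $(t_v(x)+\epsilon)/K$, where $t(x)$ comes from
Lemma~\ref{lem:peel}.

Since $\sum_{v\in\bi}\omega_v\le1$, the quantity $h_{\bi}$ is the largest
reciprocal weight. The first term of \eqref{eq:chain} is therefore at
most $2K$. As $\epsilon\downarrow0$, the second is at most
$K^{-1}(2\E M(\zeta)+4\Sigma_{\bp}(A)^2)$, which is $\lesssim K$ by
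Lemma~\ref{lem:M}. Let $T$ increase to a dense set of test vectors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
In the Euclidean case, $\sum_r\mu_r^2\le\sum_r\sigma_r^2\lesssim\Sigma(A)^2$.
This gives \eqref{eq:main} and the upper bound in \eqref{eq:extremal}.

For the lower bound, take $A\equiv a$ and
$n_r=\lfloor s_r^2/a^2\rfloor$. As $a\downarrow0$, we have
$\beta(A)\to0$, and Lemma~\ref{lem:lower} gives the first term of
\eqref{eq:extremal}. For the second term, take a diagonal tensor with $n$
entries equal to $\beta_0/\sqrt{\log(n+1)}$, where $n$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fibre}]
Coordinate test vectors give $F(U)\le\norm U_{\bp}$. For deterministic
$A$, each of $\sigma_r$, $\mu_r$ and $\beta(A)$ is $\lesssim\E F(U)$, so
Theorem~\ref{thm:lp} gives the upper bound. For random $A$, condition on
$A$. Finally, take $A\equiv1$ and $n_r=d^2$ in the Euclidean case.
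Gaussian concentration gives $\E F(U)\lesssim d$, whereas
Lemma~\ref{lem:lower} gives $\E\norm U_{\inj}\gtrsim d\sqrt{d\log d}$.
\end{proof}

\section{Arbitrary entries and unconditional norms}\label{sec:slice}

This section proves Theorem~\ref{thm:slice}. For $t>0$, put
\[
 \varphi(u,t)=\sup_{|z|\le b}(2uz-tz^2),\qquad
 \varphi_v(x,t)=\sum_{\bi\ni v}\varphi(a_{\bi}x_{\bi},t).
\]
Explicitly, $\varphi(u,t)=u^2/t$ if $|u|\le bt$, and
$\varphi(u,t)=2|u|-t$ otherwise. So $\varphi(u,t)\ge\psi(u,1/t)$, and
$\varphi$ is nonincreasing, convex and continuously differentiable in
$t$. Lagrange duality gives
\begin{equation}\label{eq:dual}
 \inf_{t>0}\,[ts+\varphi_v(x,t)]=2\norm{c_v(x)}_{(s)},\qquad s>0.
\end{equation}

\subsection{Linearization}
The next lemma shows that the minimizers in \eqref{eq:dual} can be
chosen independently of $s$, at the cost of a constant on average.

\begin{lemma}[Deterministic weights]\label{lem:linear}
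Let $T$ be finite and $\epsilon>0$. There is $t:T\to(0,\infty)^{\cV}$
such that the variables
$L_x=\sum_v[t_v(x)\zeta_v+\varphi_v(x,t_v(x))]$ satisfy
\[
 \E\max_{x\in T}L_x\le2\ee\,\E\max_{x\in T}\sum_v\norm{c_v(x)}_{(\zeta_v)}
 +\epsilon(|\cV|+\log|T|).
\]
\end{lemma}
\begin{proof}
Consider $G(t)=\epsilon\,\E\log\sum_x\ee^{L_x/\epsilon}$ on
$[\epsilon,\infty)^{T\times\cV}$. This function is continuously
differentiable, and $G(t)\ge\max_{x,v}t_v(x)$. It therefore has a
minimizer $t$. Define a random point $Y\in T$ and its conditional means by
\[
 \Prob\{Y=x\mid\zeta\}=\frac{\ee^{L_x/\epsilon}}{\sum_{x'}\ee^{L_{x'}/\epsilon}},
 \qquad m_v(x)=\E[\zeta_v\mid Y=x].
\]
The derivative of $G$ with respect to $t_v(x)$ is
$\Prob\{Y=x\}[m_v(x)+\partial_t\varphi_v(x,t_v(x))]$. Hence $t_v(x)$
satisfies the first-order condition for the convex function
$t\mapsto tm_v(x)+\varphi_v(x,t)$ on $[\epsilon,\infty)$, and so minimizes
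it. By \eqref{eq:dual}, the minimum is at most
$2\norm{c_v(x)}_{(m_v(x))}+\epsilon m_v(x)$.

We have $G(t)=\E L_Y+\epsilon H(Y\mid\zeta)$. Conditioning on $Y$ now gives
\[
 \E\max_xL_x\le G(t)
 \le2\,\E\sum_v\norm{c_v(Y)}_{(m_v(Y))}+\epsilon(|\cV|+\log|T|).
\]

Each $L_x$ is affine in $\zeta$, so $\Prob\{Y=x\mid\zeta\}$ is log-concave
in $\zeta$. Thus the conditional law of $\zeta$ given $Y=x$ is log-concave,
and so are its marginals, by Pr\'ekopa's theorem. A real log-concave
variable is at least its mean with probability at least $1/\ee$
\cite[Lemma~5.4]{LV07}. Therefore
\[
 \norm{c_v(x)}_{(m_v(x))}\le\ee\,\E\big[\norm{c_v(x)}_{(\zeta_v)}\mid Y=x\big].
\]
Substitute this in the previous display, and bound the value at $Y$ by
the maximum over $T$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:slice}]
For the upper bound, we may replace $T$ by a finite subset. Apply
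Proposition~\ref{prop:chain} with $\omega\equiv1$ and the weights of
Lemma~\ref{lem:linear}. Then $h_{\bi}=\sum_{v\in\bi}1/t_v$, and
subadditivity gives
$\sum_{\bi}\psi(a_{\bi}x_{\bi},h_{\bi}(x))\le\sum_v\varphi_v(x,t_v(x))$. So both
terms of \eqref{eq:chain} are at most $\E\max_xL_x$. Letting
$\epsilon\downarrow0$ gives $\E\norm X_T\lesssim\sum_rw_r$.

For the lower bound, fix $r$. Write $c_i=c_{(r,i)}$, $\zeta_i=\zeta_{r,i}$
and $Z_i(x)=\sum_{\bi\ni(r,i)}X_{\bi}x_{\bi}$. The processes $Z_i$ are
independent, and sign invariance gives
$\norm X_T=\sup_{x\in T}\sum_i|Z_i(x)|$. There is an absolute $C_0\ge1$ with
\[
 \Prob\{|Z_i(x)|\ge C_0^{-1}\norm{c_i(x)}_{(s)}\}\ge\ee^{-C_0s},\qquad s\ge1.
\]
This is elementary for Gaussian sums, and it is Montgomery-Smith's
theorem~\cite{MS90} for Rademacher sums. Hence $|Z_i(x)|$ stochastically
dominates $f_i(x,\zeta_i)$, where
\[
 f_i(x,s)=C_0^{-1}\norm{c_i(x)}_{(s/C_0)}\one\{s\ge C_0\}.
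\]

Let $x$ range over a finite subset of $T$, and fix real numbers $d_x$
and $u$. The events $\{d_x+f_i(x,\zeta_i)>u\}$ are nested, because $f_i$ is
nondecreasing in $s$. Thus
\[
 \Prob\{\max_x[d_x+f_i(x,\zeta_i)]>u\}
 \le\max_x\Prob\{d_x+|Z_i(x)|>u\}
 \le\Prob\{\max_x[d_x+|Z_i(x)|]>u\}.
\]
Apply this to one slice at a time, conditioning on the others, and then
exhaust $T$. We obtain
$\E\sup_x\sum_if_i(x,\zeta_i)\le\E\norm X_T$. By \eqref{eq:scaling},
$\norm{c_i(x)}_{(s)}\lesssim f_i(x,s)+\norm{c_i(x)}_2$. By Khintchine's
inequality, $\sum_i\norm{c_i(x)}_2\lesssim\E\sum_i|Z_i(x)|\le\E\norm X_T$
for each $x$. Hence $w_r\lesssim\E\norm X_T$.

For arbitrary independent centred entries, symmetrization gives
$\E\norm X_T\asymp\E\norm{X\odot\varepsilon}_T$. Condition on $X$ and use
the Rademacher case.
\end{proof}

\section{Rademacher matrices}\label{sec:rad}

We now prove Theorem~\ref{thm:rad}. Assume $a_{ij}\ge0$ and $\sigma(A)=1$.
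For the spectral norm and $b=1$, the definition of $w_1$ reads
\begin{equation}\label{eq:w1}
 w_1=\E\sup\Big\{\norm{A\odot Z}:|Z_{ij}|\le1,\
 \sum_jZ_{ij}^2\le\zeta_i\text{ for all }i\Big\}.
\end{equation}
Put $s_i=1+\zeta_i$. For a set $C$ of rows, define its mass and its load
on column $j$ by
\[
 s(C)=\sum_{i\in C}s_i,\qquad\ell_j(C)=\sum_{i\in C}a_{ij}^2s_i.
\]

\subsection{Clustering the rows}
For $k\ge1$, let $N_{j,k}=\{i:2^{-k}<a_{ij}^2\le2^{1-k}\}$. Call
$S\subseteq N_{j,k}$ \emph{heavy} if $s(S)\ge10(|N_{j,k}|+k)$, and
\emph{light} otherwise. Since $\sum_k2^{-k}|N_{j,k}|\le1$, any choice of
light sets $S_k\subseteq N_{j,k}$ satisfies
\begin{equation}\label{eq:light}
 \sum_k\ell_j(S_k)\le20\sum_k2^{-k}(|N_{j,k}|+k)\le60.
\end{equation}

We build disjoint clusters $C_1,C_2,\ldots$ of rows. A row is
\emph{free} until it is placed in a cluster. If the free rows of some
$N_{j,k}$ form a heavy set, start a new cluster $C$ with these rows. As
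long as there is a pair $(j,k)$ such that the free rows of $N_{j,k}$ form
a heavy set and $\ell_j(C)\ge2^{-k}$, add these rows to $C$. When no such
pair remains, $C$ is complete, and we start the next cluster if possible.
Put $C_0=\varnothing$.

\begin{lemma}[One cluster per column]\label{lem:column}
For every $j$ there is $m(j)\ge0$ with $\ell_j([n]\setminus C_{m(j)})\le61$.
\end{lemma}
\begin{proof}
If no $N_{j,k}$ is heavy, take $m(j)=0$ and use \eqref{eq:light}.
Otherwise, each heavy $N_{j,k}$ meets a cluster. Let $C_{m_k}$ be the
first one it meets. Then $\ell_j(C_{m_k})>2^{-k}$, so the stopping rule
shows that $N_{j,k}\setminus C_{m_k}$ is light.

Let $m^{(0)}>m^{(1)}>\cdots$ be the distinct values of the $m_k$. By
\eqref{eq:light}, the rows outside these clusters have load at most $60$.
When $C_{m^{(u)}}$ was completed, with $u\ge1$, at least $u$ heavy sets
$N_{j,k}$ were still entirely free. One of them has $k\ge u$. It was not
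added, so $\ell_j(C_{m^{(u)}})<2^{-u}$. Take $m(j)=m^{(0)}$.
\end{proof}

\begin{lemma}[Mass of the clusters]\label{lem:mass}
We have $\E\max_{m\ge0}s(C_m)\le4\log(n+1)$.
\end{lemma}
\begin{proof}
A \emph{node} is a triple $\eta=(j,k,S)$ with
$\varnothing\ne S\subseteq N_{j,k}$. Put
$\gamma_\eta=2^k\exp(-\frac52(|N_{j,k}|+k))$. A \emph{tree} consists of a
root node together with, for each row of the root, a finite set of trees
attached to that row. For a nonroot node $\eta$, let $j_\eta$ be its column
and $i_\eta$ the row to which it is attached.

Suppose that a cluster $C$ is built from the nodes
$\eta_l=(j_l,k_l,S_l)$, $0\le l\le L$. The sets $S_l$ are disjoint. The
rules of the construction give
\[
 1\le\exp\Big(\frac{s(S_l)-10(|N_{j_l,k_l}|+k_l)}4\Big)\quad(l\ge0),\qquad
 1\le2^{k_l}\sum_{i\in S_0\cup\cdots\cup S_{l-1}}a_{ij_l}^2s_i\quad(l\ge1).
\]
Multiply these inequalities and expand. Each term attaches every
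nonroot node to a row of an earlier node, and so defines a tree.
Therefore, for every cluster $C$,
\[
 \ee^{s(C)/4}\le\sum\ \prod_\eta\gamma_\eta
 \prod_{\eta\ne\mathrm{root}}a_{i_\eta j_\eta}^2
 \prod_is_i^{c_i}\ee^{s_i/2}.
\]
Here the sum is over all trees whose nodes have disjoint row sets, $i$
runs over the rows of the tree, and $c_i$ is the number of nodes attached
to $i$.

By independence, taking expectations replaces each factor
$s_i^{c_i}\ee^{s_i/2}$ by $M_{c_i}$, where $M_c=\E s_1^c\ee^{s_1/2}$. We
then drop the disjointness condition, keeping one factor $M_c$ for each
row of each node. Let $\Theta_L$ be the maximum over $j$ of the total
weight of the trees of depth at most $L$ whose root has column $j$. Put
$\Theta_{-1}=0$, and suppose that $\Theta_{L-1}\le1/4$. The sum over the
sets of trees attached to a row $i$ of the root is at most
\[
 \sum_{c\ge0}\frac{M_c}{c!}\Big(\Theta_{L-1}\sum_ja_{ij}^2\Big)^c
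 \le\E\ee^{3s_1/4}=4\ee^{3/4}<9.
\]
Summing over $S$ and $k$, and using $\ee^{5/2}>12$, gives
\[
 \Theta_L\le\max_j\sum_{k\ge1}2^k12^{-|N_{j,k}|-k}10^{|N_{j,k}|}
 \le\sum_{k\ge1}6^{-k}<\frac14.
\]
By induction this holds for all $L$. Hence
$\E\max_{m\ge0}\ee^{s(C_m)/4}\le1+n/4$, and Jensen's inequality applies.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:rad}]
We first show that every $n\times n$ matrix satisfies
\begin{equation}\label{eq:logn}
 \E\norm{A\odot\varepsilon}\lesssim\sigma(A)+R_A(\log(n+1)).
\end{equation}
Take $Z$ as in \eqref{eq:w1}. Write $A\odot Z=B'+B''$, where $B'$ keeps
the entries with $i\in C_{m(j)}$. Then $B'$ is block diagonal, with blocks
$C_m\times\{j:m(j)=m\}$. Each block has norm at most $R_A(s(C_m))$. For a
unit vector $y$, Cauchy--Schwarz in each row and Lemma~\ref{lem:column} give
\[
 \norm{B''y}_2^2\le\sum_is_i\sum_{j:\,i\notin C_{m(j)}}a_{ij}^2y_j^2\le61.
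\]
By \eqref{eq:scaling}, $R_A(s)\le(1+s/s')R_A(s')$ for all $s,s'>0$.
Lemma~\ref{lem:mass} now gives $w_1\lesssim1+R_A(\log(n+1))$. The same
bound holds for $w_2$ by transposition, and Theorem~\ref{thm:slice}
proves \eqref{eq:logn}.

The passage to \eqref{eq:rad} uses the block decomposition of
\cite{LVHY18}, as in \cite{LSw22,Lat24}. We give the details. Let $\rho$
be the right side of \eqref{eq:rad}. For every $k\ge1$, choose $I(k)$ with
$|I(k)|\le k$ and $R_{A^{I(k)}}(\log(k+1))\le\rho$, taking $I(k)=[n]$ for
$k\ge n$. Put $k_u=4^{4^u}$, $J_{-1}=\varnothing$, $J_0=I(2)$ and
\[
 J_{u+1}=J_u\cup I(k_u^2)\cup
 \{j:\max(a_{ij},a_{ji})\ge1/k_u\text{ for some }i\in J_u\}.
\]
A row or column has at most $l^2$ entries of size at least $1/l$. By
induction, $|J_u|\le k_u$ and $J_u\supseteq I(\sqrt{k_u})$. The layers
$D_u=J_u\setminus J_{u-1}$ partition $[n]$.

Let $A'$ consist of the entries whose two indices lie in layers at least
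two apart. Such an entry is less than $1/k_u$, where $u$ is the lower
layer. So at most $2l^3$ entries of $A'$ are of size at least $1/l$, and
$\beta(A')\lesssim1$. Gaussian comparison and \eqref{eq:main} give
$\E\norm{A'\odot\varepsilon}\lesssim1$.

The matrix $A-A'$ is block tridiagonal. Hence
$\norm{(A-A')\odot\varepsilon}\le3\max_u\norm{A_u\odot\varepsilon}$,
where $A_u$ is the restriction of $A$ to $(D_u\cup D_{u+1})^2$. The
dimension of $A_u$ is at most $k_{u+1}$. For $u\ge1$ it avoids
$I(\sqrt{k_{u-1}})$, so $R_{A_u}(4^u)\lesssim\rho$. For $u=0$ the same
bound follows from $R_A(1)\le1$. Thus \eqref{eq:logn} gives
$\E\norm{A_u\odot\varepsilon}\lesssim\rho$.

The inequality of Dilworth and Montgomery-Smith~\cite{DMS93} states, for
a matrix $B$ and $p\ge1$, that
\[
 (\E\norm{B\odot\varepsilon}^p)^{1/p}\lesssim\E\norm{B\odot\varepsilon}+R_B(p).
\]
Taking $B=A_u$ and $p=2\cdot4^u$ gives
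$\Prob\{\norm{A_u\odot\varepsilon}>C\lambda\rho\}\le\lambda^{-2\cdot4^u}$.
Summing over $u$ and integrating over $\lambda\ge2$, we obtain
$\E\max_u\norm{A_u\odot\varepsilon}\lesssim\rho$. This proves the upper
bound in \eqref{eq:rad}.
\end{proof}

\end{document}
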